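\documentclass{amsart}
\usepackage{amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\inte}{\operatorname{int}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Lens spaces and bindings of Reeb flows]{Universally tight lens spaces and the bindings of dynamically convex Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

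\begin{abstract}
We prove that every link of closed orbits of a dynamically convex Reeb flow on $S^3$, or on a lens space, binds a rational open book whose pages are global surfaces of section. Nothing is assumed about knot types, self-linking numbers or nondegeneracy. We also show that the characterization of standard lens spaces due to Hryniewicz, Licata and Salom\~ao holds without its assumptions on tightness, on the first Chern class and on the self-linking number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

A single closed orbit can govern a three-dimensional flow. If it bounds a global surface of section, then the dynamics reduces to a surface map, and the manifold can be rebuilt from that map. For Reeb flows this raises two questions. Which dynamical assumptions identify the contact manifold? Which closed orbits bound global surfaces of section? Hofer, Wysocki and Zehnder~\cite{char1,char2,convex} began the study of both on the tight $3$-sphere. Lens spaces were treated in~\cite{HLS}, whose main result we now recall. The terminology is explained in \S~\ref{ss_notions}.

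\begin{theorem}[Hryniewicz, Licata and Salom\~ao]\label{thm_HLS}
Let $(M,\xi)$ be a closed connected tight contact $3$-manifold with $c_1(\xi)|_{\pi_2(M)}=0$. It is a standard lens space of order $p$ precisely when some defining contact form has a $p$-unknotted prime closed Reeb orbit $K$ such that $\slk(K)=-1/p$, $\mu_{CZ}(K^p)\geq3$, and no closed orbit $P\subset M\setminus K$ with $\rho(P)=1$ is contractible in $M\setminus K$.
\end{theorem}

We first remove all the contact-topological assumptions from this statement. We then turn to our main goal, which concerns the global surfaces of section behind it. For dynamically convex flows we construct them with no assumption on the orbit at all, not even unknottedness.

\subsection{Preliminary notions}\label{ss_notions}

Let $\lambda$ be a contact form on a closed connected $3$-manifold $M$, oriented by $\lambda\wedge d\lambda$. We write $\xi=\ker\lambda$ and denote the Reeb vector field by $R$. Closed orbits may be multiply covered, and the simply covered ones are called \emph{prime}. A capping disk $D$ for a closed orbit $P$ trivializes $\xi$ along $P$. It therefore determines a transverse rotation number $\rho(P,D)$, counted in full turns, and a Conley--Zehnder index $\mu_{CZ}(P,D)$. One has $\mu_{CZ}\geq3$ if, and only if, $\rho>1$. We omit $D$ when $c_1(\xi)$ vanishes on $\pi_2(M)$. If, in addition, $\rho(P)>1$ for every contractible closed orbit, then $\lambda$ is \emph{dynamically convex}.

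A knot $K$ is \emph{$p$-unknotted} if there is an immersed disk whose interior is embedded in $M\setminus K$ and whose boundary covers $K$ exactly $p$ times. The slope of this disk along $K$ is recorded by the \emph{monodromy} of $K$, an element of $\Z/p\Z$; see~\cite[\S~3.1]{HLS}. The standard lens space $(L(p,q),\xi_{\rm std})$ is the quotient of the tight sphere $S^3\subset\C^2$ by $(z,w)\mapsto(e^{2\pi i/p}z,e^{2\pi iq/p}w)$.

\subsection{Characterizing lens spaces}

Here is our first result.

\begin{theorem}\label{main1}
Let $(M,\xi)$ be any closed connected co-orientable contact $3$-manifold and let $p\geq1$. Then $(M,\xi)$ is contactomorphic to $(L(p,k),\xi_{\rm std})$ for some $k$ if, and only if, some defining contact form has a $p$-unknotted prime closed Reeb orbit $K$ such that
\begin{itemize}
\item[(U)] no closed orbit $P$ has a capping disk $D$, with interior in $M\setminus K$, for which $\rho(P,D)=1$.
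\end{itemize}
If $K$ has monodromy $-q$, then one can take $k=q$.
\end{theorem}

In (U) the orbit $P$ may be an iterate of $K$. The contractible iterates of $K$ are the iterates of $K^p$, so the hypotheses of Theorem~\ref{thm_HLS} imply (U). The proof uses the following relative form of results from~\cite{93,char2}, proved in \S~\ref{ss_bishop}.

\begin{proposition}\label{prop_hofer}
If a prime closed Reeb orbit $K$ on a closed $3$-manifold $M$ satisfies {\rm (U)}, then $\pi_2(M\setminus K)=0$ and $\xi$ is tight on $M\setminus K$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main1}]
Necessity follows from Theorem~\ref{thm_HLS}. Conversely, let $K$ satisfy (U) and have monodromy $-q$. By~\cite[\S~3.1]{HLS} we have $M=L(p,q)\#M'$, where $K$ is a core of a genus one Heegaard splitting of the first summand. Since $\pi_2(M\setminus K)=0$, the manifold $M'$ is simply connected, so $M'=S^3$ by Perelman's theorem. The preimage of $K$ in the universal cover $S^3$ is an unknot. It again satisfies (U), so its complement is tight. A transverse unknot in an overtwisted manifold has overtwisted complement~\cite[Corollary~2.3]{Et}. Hence $\xi$ is universally tight, and so it is contactomorphic to $\xi_{\rm std}$ by the classification in~\cite{Honda}.
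\end{proof}

\subsection{Global surfaces of section}

\begin{definition}
A link $L$ of closed Reeb orbits \emph{binds an adapted rational open book} if there is a fibration $M\setminus L\to\R/\Z$ with the following properties. Each fiber is transverse to $R$, and every trajectory in $M\setminus L$ meets it in uniformly bounded forward and backward time. Each fiber is the interior of a compact connected immersed surface, called a \emph{page}, whose oriented boundary covers every component of $L$ positively.
\end{definition}

Thus the pages are global surfaces of section. Our main result is the following.

\begin{theorem}\label{main2}
Let $\lambda$ be a dynamically convex contact form on a closed connected $3$-manifold $M$, with at least one contractible closed Reeb orbit. Then $(M,\xi)$ is covered by the tight $3$-sphere, and every non-empty link of closed Reeb orbits binds an adapted rational open book. If $M=S^3$, then the pages are embedded Seifert surfaces.
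\end{theorem}

The contact form may be degenerate. The theorem applies to all dynamically convex forms on $S^3$ and on lens spaces. Examples are the strictly convex energy levels in $\R^4$~\cite{convex}, and the geodesic flows of Riemannian $2$-spheres whose curvature is more than $1/4$-pinched~\cite{HP}.

\begin{corollary}\label{cor}
Let $\lambda$ be dynamically convex.
\begin{itemize}
\item[i)] On $S^3$, any two geometrically distinct closed orbits link positively. Every link of closed orbits is fibered, and its open book supports the tight contact structure.
\item[ii)] On $L(p,q)$, every $p$-unknotted prime closed orbit bounds a disk-like global surface of section of order $p$, and hence has self-linking number $-1/p$.
\end{itemize}
\end{corollary}

\begin{proof}
For i), note that the linking number with the binding counts intersections with a page. In ii) the complement of the orbit is a solid torus, so the pages are disks.
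\end{proof}

For dynamically convex flows, such open books were known under conditions on the link. Hryniewicz~\cite{Hr} treated unknots in $S^3$ with self-linking number $-1$. The case of $p$-unknots with self-linking number $-1/p$ is~\cite[Theorem~1.12]{HLS} for nondegenerate forms and~\cite[Corollary~1.8]{HS} in general. Bindings of planar supporting open books are treated in~\cite{HSW} under linking assumptions, and links in $S^3$ all of whose components are unknots with self-linking number $-1$ are treated in~\cite{HSS1}. Recently Hryniewicz, Salom\~ao and Siefring~\cite{HSS2} proved that a closed orbit bounding an embedded symplectic disk in the filling is an unknot with self-linking number $-1$, and so excluded certain transverse knot types.

Ghys~\cite{Gh} showed that all links of closed orbits bind if the flow is \emph{right-handed}, which means that any two invariant measures link positively. Florio and Hryniewicz~\cite{FH} verified right-handedness for dynamically convex flows that satisfy an additional quantitative inequality, including the lifts of $0.7225$-pinched geodesic flows.

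\begin{remark}
We obtain the conclusion of Ghys' theorem from dynamical convexity alone, but we do not prove right-handedness. We show that two invariant measures link positively only when one of them is carried by a closed orbit.
\end{remark}

We now reduce Theorem~\ref{main2} to three propositions about $S^3$. For a prime closed orbit $P\subset S^3$ put
\[
\lk(P,P):=\rho(P)+\slk(P),
\]
the rotation number in a Seifert framing, and extend $\lk$ bilinearly to iterates. A closed orbit $K$ is \emph{positive} if $\lk(K,P)>0$ for all closed orbits $P$. A transverse knot is \emph{maximal} if it is fibered and its self-linking number is minus the Euler characteristic of the fiber. A \emph{Hopf orbit} is an unknotted prime orbit with self-linking number $-1$. For dynamically convex $\lambda$ and prime $K$, define
\[
b(K)=\min\{\lk(K,B): B\neq K\text{ is a Hopf orbit}\}.
\]
By Theorem~\ref{thm_hopf} below, $b(K)$ is a positive integer, the orbits with $b=1$ are the Hopf orbits, and these are positive.

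\begin{proposition}\label{prop_top}
Let $\lambda$ be dynamically convex on $S^3$, and let $K$ be a prime orbit with $b(K)=n\geq2$. If every prime orbit with $b<n$ is positive, then $K$ is maximal.
\end{proposition}

\begin{proposition}\label{prop_link}
Let $\lambda$ be a tight contact form on $S^3$ and let $T,n>0$. Let $B$ be a positive prime orbit or the empty set, with $\lk(\cdot,\emptyset)=0$. Denote by $\mathcal Z$ the set of closed orbits $Z$ with period at most $T$ and $\lk(Z,B)\leq n$. If every prime orbit in $\mathcal Z$ is maximal and has $\rho>1$, then every orbit in $\mathcal Z$ is positive.
\end{proposition}

\begin{proposition}\label{prop_book}
Let $\lambda$ be a dynamically convex contact form on a manifold $M$ covered by $S^3$. If all prime orbits of the lifted flow are maximal, then every non-empty link of closed orbits in $M$ binds an adapted rational open book, with embedded pages if $M=S^3$.
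\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main2}]
By~\cite{char2}, a dynamically convex closed manifold is tight and has $\pi_2=0$. Suppose that $\pi_1(M)$ is infinite. By geometrization, the universal cover is $\R^3$ and $\pi_1(M)$ is residually finite~\cite{AFW}. A contractible orbit lifts to a closed orbit inside a ball of $\R^3$, and this ball embeds in a finite cover $M'$. Let $K'\subset M'$ be the resulting prime orbit. The boundary of the ball is essential in $M'\setminus K'$, since neither side is simply connected. Proposition~\ref{prop_hofer} gives a contractible orbit with $\rho=1$, a contradiction. (Filling a large sphere in this way goes back to~\cite{EH}.) So $M$ is covered by $S^3$, and the lifted form is dynamically convex, hence tight.

On $S^3$ we show by induction on $n$ that all prime orbits with $b\leq n$ are maximal and positive. This holds for $n=1$. If it holds for $n-1$, then the orbits with $b=n$ are maximal by Proposition~\ref{prop_top}. Let $K$ be one of them, let $T$ be its period, and let $B$ be a Hopf orbit with $\lk(K,B)=n$. Every prime orbit in the corresponding set $\mathcal Z$ has $b\leq n$, so $K$ is positive by Proposition~\ref{prop_link}. This completes the induction, and Proposition~\ref{prop_book} applies.
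\end{proof}

\section{Preliminaries}

\subsection{Linking numbers}

If $L\subset M$ is a link of closed orbits, let $M_L$ be the compact manifold obtained by replacing each component with the torus of its normal rays. The field $R$ extends smoothly to $M_L$, and on the boundary it generates the linearized flow.

We shall use the standard fact that $\lambda$ is a $C^\infty$-limit of nondegenerate forms $h_k\lambda$ with $h_k=1$ and $dh_k=0$ along $L$. One can also require $h_k=1$ near finitely many given points; see~\cite{convex} and~\cite[Remark~7.2]{HLS}.

\begin{lemma}\label{lem_cont}
Let $\lambda_k\to\lambda$ be contact forms on $S^3$ with a common prime orbit $P$. If closed orbits $Z_k$ of $\lambda_k$ converge to a closed orbit $Z$ of $\lambda$, then $\lk(Z_k,P)\to\lk(Z,P)$.
\end{lemma}

\begin{proof}
Rotation numbers are continuous, so only the case where $Z=P^j$ and $Z_k$ is disjoint from $P$ needs an argument. In $S^3_P$ a subsequence converges to a closed trajectory on the boundary that covers $P$ exactly $j$ times. It makes $j\lk(P,P)$ turns relative to the Seifert framing, and so does $Z_k$ for large $k$.
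\end{proof}

\subsection{Hopf orbits}

The next statement collects results of~\cite{convex} and~\cite[Theorems~1.7 and~1.8]{Hr}. For the extension to the boundary see~\cite[\S~2.3]{FH}.

\begin{theorem}[Hofer, Wysocki and Zehnder; Hryniewicz]\label{thm_hopf}
A dynamically convex contact form on $S^3$ has a Hopf orbit. For every Hopf orbit $B$, one can identify $S^3\setminus B$ with the interior of $\R/\Z\times\D$ so that $R$ extends smoothly, is tangent to the boundary, and is positively transverse to the disks $\{t\}\times\D$. The return map has an interior fixed point, and each such point gives a Hopf orbit.
\end{theorem}

\subsection{Pseudo-holomorphic curves in symplectizations}

Let $\lambda$ be nondegenerate. Let $J$ be an $\R$-invariant almost complex structure on $\R\times M$ with $J\partial_a=R$ that restricts to a $d\lambda$-compatible complex structure on $\xi$. Consider a connected finite-energy curve with positive $d\lambda$-area. At each puncture it approaches a closed orbit along an eigenvector of the asymptotic operator. In any trivialization, the winding number of this eigenvector satisfies~\cite{props2}
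\begin{equation}\label{eq_wind}
{\rm wind}\leq\rho\ \text{ at a positive puncture},\qquad {\rm wind}\geq\rho\ \text{ at a negative puncture}.
\end{equation}

For a prime orbit $K$, a \emph{$K$-curve} is such a curve, of any genus, with exactly one positive puncture, where it is asymptotic to $K$ with multiplicity one. By Stokes' theorem its negative limits have smaller period than $K$. The following inequality is the one behind the knot filtration of~\cite{Hu}.

\begin{lemma}\label{lem_filt}
Let $M=S^3$ and let $P\neq K$ be a prime orbit. If a $K$-curve has negative limits $Z_1,\dots,Z_r$, $r\geq0$, then $\lk(K,P)\geq\sum_j\lk(Z_j,P)$. The inequality is strict if the curve meets $\R\times P$.
\end{lemma}

\begin{proof}
Truncate the curve near its punctures, and let $\gamma_j\subset S^3$ be the boundary loop near $Z_j$. Then $\lk(K,P)-\sum_j\lk(\gamma_j,P)$ counts the intersections with $\R\times P$, all of which are positive. If $Z_j$ does not cover $P$, then $\lk(\gamma_j,P)=\lk(Z_j,P)$. If it does, then $\lk(\gamma_j,P)\geq\lk(Z_j,P)$ by~\eqref{eq_wind}.
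\end{proof}

\subsection{Surface dynamics}

We use Thurston's classification of surface maps~\cite{FLP}, Nielsen fixed point theory~\cite{Ji}, and two further results. For the first see~\cite{Fried}, \cite[Expos\'e~14]{FLP} and~\cite{Th}.

\begin{theorem}[Fried; Thurston]\label{thm_fried}
Let $N$ be the mapping torus of a pseudo-Anosov map of a compact surface. A class in $H^1(N;\Z)$ that is positive on every closed orbit of the suspension flow is represented by a fibration over the circle. Its tangent plane field is homotopic to that of the original fibration through plane fields transverse to $\partial N$.
\end{theorem}

\begin{theorem}[Le Calvez~\cite{LC}]\label{thm_LC}
Let $I$ be an isotopy from the identity to a homeomorphism $\phi$ of an oriented surface. Assume that no fixed point has a contractible trajectory. Then there is an oriented topological foliation such that every trajectory of $I$ is homotopic, with fixed endpoints, to a path that crosses the leaves from right to left. Moreover, on the universal cover, the lift $\tilde\phi$ determined by $I$ maps the closed left side of each leaf into its open left side.
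\end{theorem}

\section{Topological lemmas and constructions}\label{sec_top}

In this section we prove Proposition~\ref{prop_top}. Let $\lambda,K,n$ be as in its statement, and fix a Hopf orbit $B$ with $\lk(K,B)=n$.

\subsection{The Thurston model}

Identify $S^3\setminus B$ with the interior of $V_0=\R/\Z\times\D$ as in Theorem~\ref{thm_hopf}, preserving orientations. Twist the coordinates so that the circles $\R/\Z\times\{z\}$ are pairwise unlinked. Linking numbers of closed braids in $V_0$ are then winding numbers of strands, and $\lk(\cdot,B)$ counts strands. The Reeb trajectories are the graphs of an isotopy $f_t$ of $\D$. Put $f=f_1$.

A global frame of $\xi$, projected along $R$, gives a frame of the planes tangent to the disks. We call it the \emph{global frame}. Fixed points of $f$ have self-linking number $-1$, so this frame makes $-1$ turns along $\R/\Z\times\{z\}$. The \emph{torsion} $\tau$ of an interior fixed point of $f^k$ is the rotation number of $df_t$, $0\leq t\leq k$, at that point. Dynamical convexity says that
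\begin{equation}\label{eq_torsion}
\rho=k+\tau>1 .
\end{equation}
For a connected closed braid in $V_0$, define $\slk$ by pushing it off along the global frame. This is the exponent sum minus the number of strands, which is odd.

Let $\Sigma$ be the disk $\{0\}\times\D$ with the $n$ points of $K$ blown up to circles. Choose an isotopy $\phi_s$ of $\Sigma$ from a Thurston normal form $\phi_0=\phi$ to $\phi_1=f$. Deforming $f_t$ accordingly, we identify the mapping torus of each $\phi_s$ with $V_0$ blown up along $K$. Periodic orbits of $\phi$ become closed braids, called \emph{model orbits}.

The $n$ points form a single orbit. Hence the pieces of the canonical decomposition of $\Sigma$ fall into nested families, each permuted cyclically. Up to collars, their mapping tori are
\[
N_i=V_{i-1}\setminus\inte V_i,\qquad i=1,\dots,r,
\]
where $V_0\supset\dots\supset V_r$ are solid tori with cores $K_0=\R/\Z\times\{0\},K_1,\dots,K_r=K$. The knot $K_i$ winds $w_i\geq2$ times in $V_{i-1}$, and $n=w_1\cdots w_r$. Each piece of the $i$-th family is a disk with $w_i$ holes. Its first return map permutes the holes cyclically. This map is either pseudo-Anosov, or a rotation of order $w_i$ about an interior point, the \emph{center}. For a loop $Q\subset N_i$ we have
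\begin{equation}\label{eq_sat}
\lk(Q,K)=w_{i+1}\cdots w_r\,\lk(Q,K_i).
\end{equation}

Suppose that $N_i$ is pseudo-Anosov. Let $N_i^\circ$ be its interior with the singular orbits removed, and call the model orbits in $N_i^\circ$ \emph{regular}. To each point assign the direction, measured in the global frame, of a short chord of the unstable leaf through it. This defines a homotopy class of maps $N_i^\circ\to\R P^1$. Counting full turns gives a class
\[
\varrho\in H^1(N_i^\circ;\tfrac12\Z).
\]
Let $\mathfrak l,\mathfrak m$ be the Seifert longitude and the meridian of $V_{i-1}$. Let $m\geq1$ be the number of unstable prongs on the outer boundary circle of a piece. The model orbits on the outer boundary of $N_i$ are homologous to a positive multiple of $\mathfrak l+c\,\mathfrak m$, where $cm\in\Z$. The number $c$ is the fractional Dehn twist coefficient in the Seifert framing.

\subsection{From model orbits to Reeb orbits}

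The first two lemmas are forms of the isotopy stability of pseudo-Anosov dynamics; compare~\cite{AF,Bo}.

\begin{lemma}\label{lem_nielsen}
Let $x$ be a fixed point of $\phi^k$ in the interior of a pseudo-Anosov piece, or a center with minimal period $k$. Let $g$ be the lift of $\phi^k$ to the universal cover $\tilde\Sigma$ that fixes a lift $\tilde x$ of $x$. Then $\tilde x$ has non-zero index, $g$ has no other fixed point, and $g$ preserves no boundary line of $\tilde\Sigma$ or of the lifted piece containing $\tilde x$.
\end{lemma}

\begin{proof}
The index is $1$ or $1-p$, where $p\geq2$ is the number of prongs. In the periodic case, $g$ acts on the lifted piece as a non-trivial rotation of a hyperbolic surface with geodesic boundary. So it has no other fixed point there and preserves no boundary line. In the pseudo-Anosov case, collapse each boundary line of the lifted piece to a point. The singular flat metric is then CAT(0), and $g$ is affine. The geodesic from $\tilde x$ to a second fixed point would be invariant. This is impossible, because $g$ rescales both transverse measures. In either case the rest of $\tilde\Sigma$ is attached along the boundary lines of the piece, so none of its components is preserved.
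\end{proof}

\begin{lemma}\label{lem_persist}
Let $Q$ be a model orbit in the interior of a pseudo-Anosov $N_i$, or the orbit of a center. Then some closed Reeb orbit $\hat Q$, disjoint from $B\cup K$, has the same linking numbers with $B$ and $K$ as $Q$. If $Q\neq S$ both lie in the interior of a pseudo-Anosov $N_i$, then $\hat Q,\hat S$ can be chosen disjoint and with $\lk(\hat Q,\hat S)=\lk(Q,S)$.
\end{lemma}

\begin{proof}
Take $x\in Q$ with minimal period $k$. Let $g_s$ be the lifts of $\phi_s^k$ that continue the map $g$ of Lemma~\ref{lem_nielsen}. No $g_s$ preserves a boundary line, so all their fixed points are interior. A deck transformation that commutes with $g_s$ commutes with $g$, hence fixes $\tilde x$ and is trivial. Therefore $\{(s,\tilde z):g_s(\tilde z)=\tilde z\}$ projects homeomorphically onto an open and closed subset of $\{(s,z):\phi_s^k(z)=z\}$, and it is compact. Since the index is non-zero, this set contains a continuum from $s=0$ to $s=1$~\cite{Br}. Linking numbers with $B$ and $K$ are locally constant along it, and a point with $s=1$ gives $\hat Q$.

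For two orbits, apply the same argument to the product map on $\tilde\Sigma\times\tilde\Sigma$, whose index is the product of the two indices. It suffices to check that the two continued points never lie on one $\phi_s$-orbit. If they did, then for a common period $k$ the two corresponding lifts of $\phi_s^k$ would be conjugate by a lift of a power of $\phi_s$. This relation persists to $s=0$, where Lemma~\ref{lem_nielsen} gives $Q=S$.
\end{proof}

Rotation numbers are not constant along these continua, so they need a different argument. It uses unlinked sets of fixed points, in the spirit of~\cite{LC}.

\begin{lemma}\label{lem_rot}
Every regular model orbit $Q$ satisfies $\varrho(Q)>0$.
\end{lemma}

\begin{proof}
Take $x\in Q$ and a period $k$ such that $\phi^k$ preserves each prong at $x$. Let $\tau\in\Z$ be the number of turns made in $\D$ by a short unstable chord during time $k$. Then $k+\tau$ is a positive multiple of $\varrho(Q)$. By~\eqref{eq_torsion}, it suffices to find an interior fixed point of $F=f^k$ with torsion $\tau$. Suppose there is none. Let $\mathcal N$ be the compact union of those Nielsen classes of $F:\Sigma\to\Sigma$ that miss $\partial\Sigma$.

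Near $x$, the map $\phi^k$ is the time-one map of a linear saddle vector field. Slow this field down so that it vanishes exactly on a small closed disk $\Delta$ around $x$. We get a map $F_0$, isotopic to $\phi^k$, for which $\Delta$ is an entire Nielsen class of index $-1$. Any two points of $\Delta$ wind $\tau$ times around each other. Here and below, winding is computed with an isotopy from the identity along which the points of $K$ trace the same braid as under $f_t$, $0\leq t\leq k$. Since $n\geq2$, this determines the isotopy up to homotopy.

We claim that for every $l\geq0$ there are a set $X\subset\inte\Delta$ of $l$ points and an isotopy $F_s$ of $\Sigma$ that fixes $X$ and joins $F_0$ to a conjugate $F_1=h^{-1}Fh$. Here $h$ is the end of a smooth isotopy compactly supported in $\inte\Sigma$. By Lemma~\ref{lem_nielsen} we then have $h(X)\subset\mathcal N$, and any two points of $h(X)$ wind $\tau$ times around each other.

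The case $l=0$ is clear. Given $X$, blow up $\Sigma$ at its points. The blown-up disk $\Delta$ is a Nielsen class of $F_0$ of index $-1-l\neq0$. So $F_1$ has a fixed point $y$ in the corresponding class. This means that there is a path $\gamma$ from a point $x_0\in\inte\Delta\setminus X$ to $y$ such that $s\mapsto F_s(\gamma(s))$ is homotopic to $\gamma$. By Lemma~\ref{lem_nielsen}, $y\notin\partial\Sigma$. If $y$ were on the circle over some $x'\in X$, it would be an invariant tangent ray at $x'$ that turns as often as $x_0$ winds around $x'$. Then $h(x')$ would have torsion $\tau$. So $y\in\inte\Sigma\setminus X$.

Choose a smooth isotopy $h_s$, compactly supported in $\inte\Sigma\setminus X$, with $h_0={\rm id}$ and $h_s(x_0)=\gamma(s)$. The isotopy $h_s^{-1}F_sh_s$ moves $x_0$ along a loop that is contractible in $\Sigma\setminus X$. It can therefore be deformed, keeping its ends, so that it fixes $X\cup\{x_0\}$. This proves the claim.

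Letting $l\to\infty$, we find points $y_l\neq y_l'$ in $\mathcal N$ that wind $\tau$ times around each other and have a common limit $y$. A limit of the unit vectors from $y_l$ to $y_l'$ is fixed by $dF(y)$ and makes $\tau$ turns. So $y$ has torsion $\tau$, a contradiction.
\end{proof}

\subsection{The outermost piece}

We now use the choice of $B$. Let $Q$ be the model orbit of an interior fixed point of the outermost piece. By Lemma~\ref{lem_persist} and Theorem~\ref{thm_hopf}, $\hat Q$ is a Hopf orbit, so $\lk(Q,K)\geq b(K)=n$. By~\eqref{eq_sat},
\begin{equation}\label{eq_min}
\lk(Q,K_1)\geq w_1 .
\end{equation}

\begin{lemma}\label{lem_twist}
If $N_1$ is pseudo-Anosov, then its coefficient satisfies $c>1$.
\end{lemma}

\begin{proof}
Collapse the inner boundary circles of the outermost piece to $w_1$ marked points, and its outer circle to a point $\infty$. Then $\phi$ acts on $\R^2\cup\{\infty\}$, with finitely many fixed points and dense periodic points. Let $I$ be the isotopy of $\R^2$ from the identity to $\phi$ that describes the model orbits, composed with one full clockwise turn. Let $X\subset\R^2$ be a maximal set of fixed points such that $I$ can be deformed to fix $X$ pointwise. By maximality, Theorem~\ref{thm_LC} applies on $\R^2\setminus X$. Call a path \emph{transverse} if it crosses the resulting foliation from right to left.

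The relation of being joined by a transverse path is open and transitive. Since periodic points are dense, every point lies on a transverse loop. The winding number function of such a loop is bounded, and it changes in the same direction each time a given leaf crosses the loop. So a leaf crosses the loop only finitely often. It follows that every leaf runs from one point of $X\cup\{\infty\}$ to a different one.

\emph{Step 1: no leaf starts at $\infty$.} Suppose that a leaf $\alpha$ runs from $\infty$ to $x\in X$. Transverse paths cross $\alpha$ clockwise around $x$. The periodic trajectory of the marked points is homotopic to a transverse loop. By~\eqref{eq_min}, its winding number around $x$ is $\lk(Q,K_1)-w_1\geq0$, where $Q$ is the orbit of $x$. So this loop misses $\alpha$. Hence, in the universal cover of $\R^2\setminus X$, the closed strip between a lift $\tilde\alpha$ and $\tilde\phi(\tilde\alpha)$ contains no lift of a marked point.

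The lifted trajectory of any point of $\tilde\alpha$ contains a subpath that crosses this strip. For points near the two ends of $\alpha$, these subpaths project into arbitrarily small neighborhoods of $x$ and $\infty$. Since the strip is simply connected, $\alpha$ and $\phi(\alpha)$ are properly homotopic, as rays based at $x$, in the complement of the marked points. Then the lift of $\phi$ that fixes $\tilde x$ preserves a boundary line of the lifted piece. This contradicts Lemma~\ref{lem_nielsen}.

\emph{Step 2: the foliation is radial near $\infty$.} Take a small closed disk around $\infty$. Suppose that forward half-leaves from points arbitrarily close to $\infty$ leave this disk. A limit of their first exit points then has its backward half-leaf inside the disk. That leaf starts at $\infty$, contrary to Step~1. So $\infty$ is a sink, and on its basin the foliation is homeomorphic to the radial one. On the universal cover of the punctured basin, label the leaves by a coordinate $\Theta\in\R$ that increases counter-clockwise. By Theorem~\ref{thm_LC}, $\tilde\phi$ strictly increases $\Theta$ near $\infty$.

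\emph{Step 3: conclusion.} The map $\tilde\phi^m$ moves every lifted prong at $\infty$ by $m(c-1)$ counter-clockwise turns. Suppose that $c\leq1$. Composing with $m(1-c)\geq0$ counter-clockwise deck turns gives a map $G$ that preserves all lifted prongs and still strictly increases $\Theta$.

Take a lifted stable prong $\sigma^s$, and the adjacent unstable prong $\sigma^u$ on its clockwise side. On the sector between them, $G$ has the form $(a,b)\mapsto(\Lambda^{-1}a,\Lambda b)$ with $\Lambda>1$, where the origin represents $\infty$. Thus $G^j(a,\Lambda^{-j}b)=(\Lambda^{-j}a,b)$. Letting $j\to\infty$ gives $\Theta(a,0)\leq\Theta(0,b)$ for all small $a,b>0$. Since $G$ strictly increases $\Theta$ on both prongs, there is $\theta$ such that $\Theta<\theta$ on $\sigma^s$ and $\Theta>\theta$ on $\sigma^u$ near $\infty$. This places $\sigma^u$ on the counter-clockwise side of $\sigma^s$, a contradiction.
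\end{proof}

\subsection{A formula for the linking number}

Let $N_i$ be pseudo-Anosov. Let $S_j$ be its interior singular orbits, with $p_j\geq3$ prongs. Let $w\in H^1(V_{i-1};\Z)$ be the class with $w(\mathfrak l)=1$.

\begin{lemma}\label{lem_formula}
Each inner boundary circle has exactly one unstable prong, and $w(S_j)<w_i$ for all $j$. In $H^1(N_i^\circ)$ we have
\begin{equation}\label{eq_formula}
\lk(\cdot,K_i)=2\varrho+\sum_j(p_j-2)\lk(\cdot,S_j)+\bigl(cm+2\slk(K_{i-1})\bigr)w .
\end{equation}
Moreover, $\varrho(\mathfrak l+c\,\mathfrak m)=c-\slk(K_{i-1})$.
\end{lemma}

\begin{proof}
If the inner circles have $p$ prongs, the Euler--Poincar\'e formula reads
\[
(2-p)w_i=m+2+\sum_j(p_j-2)w(S_j).
\]
This gives the first two assertions.

On $\partial V_{i-1}$, the line tangent to the meridian circles makes one turn along $\mathfrak m$ and $-\slk(K_{i-1})$ turns along $\mathfrak l$, relative to the global frame. Relative to this line, the unstable direction just inside the boundary makes $m/2$ turns along $\mathfrak m$. It makes no turns along $\mathfrak l+c\,\mathfrak m$, because a prong stays transverse to the boundary. Hence $\varrho(\mathfrak l+c\,\mathfrak m)=c-\slk(K_{i-1})$ and $2\varrho(\mathfrak l)=-2\slk(K_{i-1})-cm$.

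On the meridians of $K_i$ and $S_j$, the class $2\varrho$ takes the values $1$ and $2-p_j$. These meridians and $\mathfrak l$ form a basis of $H_1(N_i^\circ)$, dual to the classes $\lk(\cdot,K_i)$, $\lk(\cdot,S_j)$ and $w$. Formula~\eqref{eq_formula} follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_top}}

We show by induction that $K_i$ is fibered with fiber of Euler characteristic $-\slk(K_i)$, and that $\slk(K_i)\geq1$ for $i\geq1$. The knot $K_0$ is an unknot with $\slk=-1$. Let $i\geq1$ and $y=\lk(\cdot,K_i)\in H^1(N_i;\Z)$. We claim that $\slk(K_i)\geq1$, and that $y$ is represented by a fibration whose fiber $F$ satisfies
\begin{equation}\label{eq_chi}
\chi(F)=w_i\slk(K_{i-1})-\slk(K_i).
\end{equation}
The claim completes the induction. Indeed, $\partial F$ consists of one Seifert longitude of $K_i$ and $w_i$ Seifert longitudes of $K_{i-1}$. So the fibration glues to $w_i$ times the fibration of the exterior of $K_{i-1}$, and the new fiber has Euler characteristic $-\slk(K_i)$.

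\emph{The periodic case.} Here $K_i$ is the $(w_i,e)$-cable of $K_{i-1}$, where $e=\lk(Q,K_i)$ and $Q$ is the orbit of the center. The Reeb orbit $\hat Q$ has $\lk(\hat Q,B)=w_1\cdots w_{i-1}<n$, so it is positive by hypothesis. By~\eqref{eq_sat} we get $e>0$. The cable space fibers in the class $y$ with $\chi(F)=-e(w_i-1)$, and
\[
\slk(K_i)=w_i\slk(K_{i-1})+e(w_i-1).
\]
This proves~\eqref{eq_chi}, and also $\slk(K_i)\geq1$ if $i\geq2$. If $i=1$, then~\eqref{eq_min} and $\gcd(e,w_1)=1$ give $e>w_1\geq2$, so again $\slk(K_1)\geq1$.

\emph{The pseudo-Anosov case.} A Markov partition of a pseudo-Anosov map is transitive. So for every boundary orbit $d$ there are regular orbits that follow $d$ arbitrarily many times and make one excursion of bounded length. Consequently, a class in $H^1(N_i^\circ;\R)$ that is non-negative on regular orbits is non-negative on boundary orbits.

By Lemma~\ref{lem_rot} this applies to $\varrho$. If $i\geq2$, then Lemma~\ref{lem_formula} gives $c\geq\slk(K_{i-1})\geq1$. If $i=1$, then Lemma~\ref{lem_twist} shows that the integer $cm$ is at least $2$. In both cases
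\[
c>0,\qquad cm+2\slk(K_{i-1})\geq0 .
\]

Next, $\lk(S_j,B)=w_1\cdots w_{i-1}w(S_j)<n$. So every Reeb orbit $\hat S_j$ given by Lemma~\ref{lem_persist} is positive by hypothesis. That lemma then yields $y(S_j)>0$, and $\lk(Q,S_j)>0$ for every regular orbit $Q$. Now~\eqref{eq_formula} gives
\[
y(Q)\geq2\varrho(Q)>0\qquad\text{for every regular orbit }Q.
\]

It remains to evaluate $y$ on the boundary orbits. On the outer boundary, $y(\mathfrak l+c\,\mathfrak m)=cw_i>0$. An inner boundary orbit $d$ is a longitude of $K_i$, namely the push-off along the single prong. Therefore $\varrho(d)=y(d)-\slk(K_i)$. We also know that $y(d)\geq2\varrho(d)\geq0$. It follows that $\slk(K_i)\geq\varrho(d)\geq0$. Since $\slk(K_i)$ is odd, we get $\slk(K_i)\geq1$ and $y(d)\geq1$.

Thus $y$ is positive on all closed orbits, and Theorem~\ref{thm_fried} provides the fibration. By the last assertion of that theorem, $\chi(F)$ is the number of turns made along $\partial F$ by the line tangent to the meridian circles, relative to the global frame. The longitude of $K_i$ contributes $-\slk(K_i)$. Each of the $w_i$ oppositely oriented longitudes of $K_{i-1}$ contributes $\slk(K_{i-1})$. This is~\eqref{eq_chi}, and the proof is complete. \qed

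\section{Bubbling-off analysis}

\subsection{Proof of Proposition~\ref{prop_hofer}}\label{ss_bishop}

We run the disk-filling argument of Hofer, Wysocki and Zehnder and keep track of $K$. Suppose that the conclusion fails. Let $F\subset M\setminus K$ be an overtwisted disk or, if there is none, an embedded sphere that is essential in $M\setminus K$. By Giroux's elimination lemma we may take $F$ in the normal form of~\cite{93}, with one elliptic singular point on the disk and two on the sphere.

Choose nondegenerate forms $\lambda_k=h_k\lambda\to\lambda$ that keep $K$ as an orbit and equal $\lambda$ near the singular points. Fix $k$. Perturb $F$ slightly so that it contains no closed orbit of $\lambda_k$, and take $J$ standard near the singular points and generic elsewhere.

We quote the following facts from~\cite{93,unknotted,char2}; see also~\cite{AH}. A Bishop family of holomorphic disks with boundary on $\{0\}\times F$ issues from a singular point. Its energy is bounded by a constant $C$ independent of $k$. One of two things happens.
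\begin{itemize}
\item[a)] $F$ is a sphere, and the projected disks sweep out a null-homotopy of $F$.
\item[b)] A sequence of disks converges to a bubbling-off tree of genus zero curves, whose root is a Fredholm regular disk with $r\geq1$ negative punctures.
\end{itemize}
In b), every orbit in the tree is capped off by subdisks of the converging disks. With these cappings, the limits $P_1,\dots,P_r$ of the root satisfy the index inequality
\begin{equation}\label{eq_index}
1-\sum_j\bigl(\mu_{CZ}(P_j)-1\bigr)\geq0 .
\end{equation}

The Bishop disks have boundary away from $K$, and the first ones miss $\R\times K$. By positivity of intersections they all miss it. This excludes a).

Consider a curve of the tree other than the root, with positive limit $Z$ and negative limits $Z_j$. If it covers a trivial cylinder, then it has a negative puncture and $\rho(Z)=\sum_j\rho(Z_j)$. Otherwise the inequality ${\rm wind}_\pi\geq0$ of~\cite{props2} and~\eqref{eq_wind} give $\rho(Z)-1\geq\sum_j(\rho(Z_j)-1)$. By induction from the bottom of the tree, all its orbits have $\rho\geq1$, and hence $\mu_{CZ}\geq2$. Now~\eqref{eq_index} forces $\mu_{CZ}(P_1)=2$, that is, $\rho(P_1)=1$.

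As $k\to\infty$, a subsequence of these orbits, whose periods are at most $C$, converges to a closed orbit $P$ of $\lambda$. So there are loops converging to $P$ that bound disks in $M\setminus K$. Join them to $P$ by thin annuli, taken radial in a tubular neighborhood of $K$ if $P$ covers $K$. We obtain capping disks $D_k$ for $P$, with interior in $M\setminus K$, such that $\rho(P,D_k)\to1$. These numbers differ by integers, so they eventually equal $1$. This contradicts (U). \qed

\subsection{Curves with one simple positive end}\label{ss_compact}

Let $\lambda$ be a nondegenerate tight contact form on $S^3$, let $J$ be as in Section~2, and let $K$ be a prime orbit. By~\cite{El}, we can identify the symplectization with $\R^4\setminus\{0\}$. A compatible almost complex structure $J'$ on $\R^4$ is \emph{admissible} if it equals $J$ outside a compact set.

Fix $g_0\geq0$. Let $\M(J')$ be the space of connected finite-energy $J'$-holomorphic curves in $\R^4$, of genus at most $g_0$, with a single puncture at which they are asymptotic to $K$. They are somewhere injective because $K$ is prime. Let $U(J')$ be the union of their images.

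\begin{lemma}\label{lem_compact}
Assume that no $K$-curve has a negative puncture.
\begin{itemize}
\item[i)] Let $J_k\to J'$ be admissible and equal to $J$ outside a fixed compact set. If $q_k\in U(J_k)$ and $q_k\to q$, then $q\in U(J')$.
\item[ii)] If $U(J')=\R^4$, then every $x\in S^3\setminus K$ lies on the projection of a $K$-curve.
\end{itemize}
\end{lemma}

\begin{proof}
Apply SFT compactness~\cite{sft} to curves with a marked point. In i) this point is mapped to $q_k$. In ii) it is mapped to $(a_k,x)$, with $a_k\to+\infty$. By exactness, every non-constant component of the limit has a positive puncture. Reading the building from the top, each symplectization level therefore has exactly one non-constant component. It is either the trivial cylinder over $K$ or a $K$-curve, and a $K$-curve ends the building.

In i) the level in $\R^4$ is not empty, so it consists of an element of $\M(J')$ with constant components attached. This element passes through $q$. In ii) the marked point lies in a symplectization level and off $\R\times K$, so its image lies on a $K$-curve.
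\end{proof}

\section{Existence of curves asymptotic to a maximal orbit}

We keep the notation of \S~\ref{ss_compact} and prove the following alternative.

\begin{proposition}\label{prop_curves}
Let $K$ be maximal with $\rho(K)>1$. Then either some $K$-curve has a negative puncture, or every point of $S^3\setminus K$ lies on the projection of a $K$-curve.
\end{proposition}

\subsection{An initial curve}

By Etnyre and Van Horn-Morris~\cite[Corollary~1.2 and Theorem~1.6]{EV}, a maximal transverse knot in the tight $S^3$ is the binding of a supporting open book. So there is a contact form $\lambda'$ for $\xi$ that is positive on $K$, with $d\lambda'>0$ on the interior of a page.

Parametrize a collar of the page by $\sigma(r,t)$, with $K=\{r=0\}$ and $\lambda'(\partial_t\sigma)>0$. Place the page at level $0$ in $(\R\times S^3,d(e^a\lambda'))$. Replace its collar by the surface $(s,t)\mapsto(a(s),\sigma(r(s),t))$, where $a'\geq0$, $r'\leq0$, and $a'>0$ unless $r'<0<r$. For large $s$ take $r=0$ and $a=s$. The symplectic form evaluates on $(\partial_s,\partial_t)$ to
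\[
e^a\bigl(a'\lambda'(\partial_t\sigma)+r'd\lambda'(\partial_r\sigma,\partial_t\sigma)\bigr)>0 .
\]
We obtain an embedded symplectic surface $C_0\subset\R^4$ that agrees with $\R\times K$ outside a compact set. Let $g_0$ be its genus, and choose an admissible $J_0$ with $C_0\in\M(J_0)$.

\subsection{The normal operator}\label{ss_normal}

Let $u:(\dot S,j)\to\R^4$ be an element of $\M(J')$ of genus $g$. Let $\delta$ be the number of zeros of $du$, counted with multiplicity. The Fredholm index of $u$ is $d=2g-1+\mu_{CZ}(K)$.

We recall some facts from~\cite[\S~3]{We}. The image of $du$ extends to a complex line bundle $T_u\subset u^*T\R^4$. The linearized Cauchy--Riemann operator $D$ induces a Cauchy--Riemann type operator $D^N:W^{1,p}\to L^p$, $p>2$, on the quotient bundle $N_u$. Its index is $d-2\delta$. The curve $u$ is Fredholm regular if, and only if, $D^N$ is onto. In that case, every element of $\ker D^N$ is the normal part of a tangent vector to the moduli space. Relative to the global frame of $\xi$ at the puncture, $c_1(N_u)=2g-1-\delta$.

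We regard solutions of the adjoint equation as $N_u^*$-valued $(1,0)$-forms $\psi$, of class $L^{p'}$ with $1/p+1/p'=1$, paired with the target of $D^N$ by $\operatorname{Re}\int\psi\wedge\cdot\,$. The next lemma is the usual count behind automatic transversality.

\begin{lemma}\label{lem_zeros}
A non-zero solution $\psi$ of the adjoint equation with $e\in\{0,1\}$ simple poles has at most $\delta-2+e$ zeros. In particular, $C_0$ is regular.
\end{lemma}

\begin{proof}
The bundle $T^*\dot S\otimes N_u^*$ has relative Chern number $\delta$. On the end write $\psi=\psi_0\,d(s+it)$. Then $i\bar\psi_0$ decays along an eigenvector of the asymptotic operator with positive eigenvalue. Such an eigenvector has winding number at least $\rho(K)>1$. Thus $\psi_0$ has winding number at most $-2$. By the similarity principle, all zeros count positively.
\end{proof}

For $q\in\R^4$ let $h_q(x)=|x-q|^2$. Suppose that $u$ is regular and $u(z_0)\neq q$, and put $\ell=dh_q(u(z_0))$. We call $(u,z_0)$ \emph{stationary} for $q$ if $\ell$ vanishes on the fiber of $T_u$ at $z_0$, and $\ell(\eta(z_0))=0$ for all $\eta\in\ker D^N$. Since $D^N$ is onto, there is then a form $\psi\in L^{p'}$ with
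\begin{equation}\label{eq_psi}
\ell(\eta(z_0))=\operatorname{Re}\int\psi\wedge D^N\eta\qquad\text{for all }\eta\in W^{1,p}(N_u).
\end{equation}
It solves the adjoint equation away from $z_0$ and has a simple pole at $z_0$.

A critical point of $u$ is an \emph{ordinary cusp} if, in a holomorphic coordinate $z$ centered there,
\begin{equation}\label{eq_cusp}
u(z)=u(0)+z^2e_1+z^3e_2+O(|z|^4),
\end{equation}
where $e_1,e_2$ is a complex basis of $(\R^4,J'(u(0)))$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem_generic}
Let $O\subset\R^4$ be an open ball. There are admissible structures $J'$, equal to $J_0$ outside $O$ and arbitrarily $C^\infty$-close to $J_0$, such that every $u\in\M(J')$ meeting $O$ has the following properties. It is regular. If $(u,z_0)$ is stationary for some $q\in\Q^4$, then $du(z_0)\neq0$ and all critical points of $u$ are ordinary cusps.
\end{lemma}

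\subsection{The second variation at a cusp}

Curves with cusps can be stationary, so first order arguments do not show that $U(J')$ is open. We use Shevchishin's observation~\cite{Sh}, made for closed curves in the symplectic isotopy problem, that cusps make the second variation indefinite.

\begin{lemma}\label{lem_saddle}
Let $J'$ be as in Lemma~\ref{lem_generic} and let $q\in\Q^4\setminus U(J')$. Then the minimum of $h_q$ on $U(J')$ is not attained in $O$.
\end{lemma}

\begin{proof}
Suppose it is attained at $u(z_0)\in O$. The leading term of $u-u(z_0)$ at $z_0$ has the form $z^ke$, where $e$ spans $T_u$. Minimality therefore forces $\ell$ to vanish on $T_u$. Varying $u$, we see that $(u,z_0)$ is stationary. So $u$ has exactly $\delta$ critical points, all of them ordinary cusps distinct from $z_0$. By Lemma~\ref{lem_zeros}, the form $\psi$ in~\eqref{eq_psi} has at most $\delta-1$ zeros. Hence there is a cusp $z_1$ with $\psi(z_1)\neq0$.

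Use the coordinate of~\eqref{eq_cusp} at $z_1$, and fix $a\in\C$. Let $Y$ be a vector field on $\dot S\setminus\{z_1\}$ that equals $a/z$ near $z_1$ and vanishes outside a small disk not containing $z_0$. Since $du$ vanishes at $z_1$, the section $du(Y)$ extends over $z_1$. The Lie derivative $L_Yj$ is supported in an annulus. The pair $(du(Y),L_Yj)$ solves the linearization of the equation $du+J'\circ du\circ j=0$. By regularity it is the initial velocity of a smooth path $(u_t,j_t)$ of solutions, which represent elements of $\M(J')$. We may take $j_t=j$ near $z_0$, near $z_1$ and near the puncture.

Let $\chi_t$ be the local flow of $Y$. On compact subsets of $\dot S\setminus\{z_1\}$, the pairs $(u\circ\chi_t,\chi_t^*j)$ form a second path of solutions with the same initial velocity. The difference of the two accelerations therefore solves the linearized equation. Its first component is
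\[
\zeta=\partial_t^2u_t|_{t=0}-Y(Yu).
\]
A variation of $j$ contributes only a term with values in $T_u$. So the normal part $\zeta^N$ satisfies $D^N\zeta^N=0$ away from $z_1$. It is of class $W^{1,p}$ on the end, where $Y=0$. By~\eqref{eq_cusp},
\[
Yu=2ae_1+3aze_2+O(|z|^2),\qquad Y(Yu)=3a^2z^{-1}e_2+O(1).
\]
Thus $\zeta^N$ has a simple pole at $z_1$, with residue $-3a^2[e_2]$.

Apply~\eqref{eq_psi} to $\zeta^N$ cut off near $z_1$, and shrink the cut-off. We obtain
\[
\ell(\zeta^N(z_0))=\operatorname{Re}(\kappa a^2),
\]
where $\kappa$ is a non-zero constant times the value of $\psi(z_1)$ on $\partial_z\otimes[e_2]$. In particular $\kappa\neq0$. Since $Y$ vanishes near $z_0$, the function $t\mapsto h_q(u_t(z_0))$ has first derivative $0$ and second derivative $\operatorname{Re}(\kappa a^2)$ at $t=0$. The latter is negative for a suitable $a$, which contradicts minimality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_curves}]
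Assume that no $K$-curve has a negative puncture. Let $O$ be a ball that meets $C_0$, and take $J'$ close to $J_0$ as in Lemma~\ref{lem_generic}. The set $U(J')$ is closed by Lemma~\ref{lem_compact}, and it meets $O$ because $C_0$ is regular. If it did not contain $O$, it would have a boundary point in $O$. For a rational point $q\notin U(J')$ close to this boundary point, the minimum of $h_q$ on $U(J')$ would be attained in $O$. Lemma~\ref{lem_saddle} excludes this, so $O\subset U(J')$.

Letting $J'\to J_0$, Lemma~\ref{lem_compact}~i) gives $O\subset U(J_0)$. Since $O$ can be arbitrarily large, $U(J_0)=\R^4$. Lemma~\ref{lem_compact}~ii) finishes the proof.
\end{proof}

\section{Constructing global surfaces of section}

\subsection{Proof of Proposition~\ref{prop_link}}

Suppose that, for some prime orbit $P$, an orbit $Z$ of period at most $T$ satisfies
\begin{equation}\label{eq_bad}
\lk(Z,B)\leq n,\qquad\lk(Z,P)\leq0 .
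\end{equation}
By Lemma~\ref{lem_cont} these orbits form a compact set. Let $T_*$ be their least period. Any solution of~\eqref{eq_bad} with period $T_*$ is prime, because its underlying prime orbit is also a solution. So it is maximal and has $\rho>1$. It differs from $B$, since $B$ is positive. It differs from $P$, since a maximal orbit with $\rho>1$ has $\rho+\slk>0$. Let $Z_*$ be such a solution.

Choose nondegenerate forms $\lambda_k=h_k\lambda\to\lambda$ that keep $Z_*$, $P$ and $B$ as orbits with the same periods. Let $K_k$ be an orbit of $\lambda_k$ of least period among those satisfying~\eqref{eq_bad}. Its period is at most $T_*$. By Lemma~\ref{lem_cont}, a subsequence converges to a solution of~\eqref{eq_bad} for $\lambda$, necessarily of period $T_*$. Hence, for large $k$, the orbit $K_k$ is prime, is maximal, has $\rho>1$, and differs from $P$ and $B$. If $B\neq\emptyset$, the same lemma shows that for large $k$ all orbits of $\lambda_k$ with period at most $T_*$ link $B$ positively.

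Apply Proposition~\ref{prop_curves} to $K_k$. Suppose that a $K_k$-curve has negative limits $Z_1,\dots,Z_r$ with $r\geq1$. Lemma~\ref{lem_filt} gives
\[
\sum_j\lk(Z_j,B)\leq n,\qquad\sum_j\lk(Z_j,P)\leq0 .
\]
The terms of the first sum are non-negative, so some $Z_j$ satisfies~\eqref{eq_bad}. Its period is smaller than that of $K_k$, a contradiction. Therefore some $K_k$-curve without negative punctures meets $\R\times P$. Then Lemma~\ref{lem_filt} gives $\lk(K_k,P)>0$, again a contradiction. \qed

\subsection{Invariant measures}

Proposition~\ref{prop_link} makes no assumption on orbits of period larger than $T$ when $B=\emptyset$. This allows us to close up recurrent trajectories by a crude perturbation, as in Franks' lemma on chains of free disks~\cite{Franks}.

\begin{lemma}\label{lem_measure}
Let $\lambda$ be dynamically convex on $S^3$, with all prime orbits maximal. Let $K$ be a prime orbit, and let $\beta$ be a closed $1$-form on $S^3_K$ representing $\lk(\cdot,K)$. Then $\int\beta(R)\,d\nu>0$ for every invariant probability measure $\nu$ on $S^3_K$.
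\end{lemma}

\begin{proof}
We may assume that $\nu$ is ergodic. Let $T$ be the period of $K$. By Proposition~\ref{prop_link} with $B=\emptyset$, the orbit $K$ is positive. This settles the cases where $\nu$ is carried by the boundary torus or by a closed orbit.

Otherwise the support of $\nu$ contains a non-periodic point of $S^3\setminus K$. Around it take a flow box $\Pi=[-\epsilon,\epsilon]\times\Delta_r$, disjoint from $K$, on which $\lambda=dt+\frac12(x_1dx_2-x_2dx_1)$. Here $\Delta_r$ is the open disk of radius $r$. For small $r$, a trajectory that leaves $\Pi$ needs time larger than $T$ to return.

For $z\in\Delta_r$, follow the trajectory from $(0,z)$ to its first return $(0,z')$, and close it up inside $\{0\}\times\Delta_r$ to a loop $\gamma_z$. The integrals of $\beta$ over the closing arcs form a bounded coboundary for the return map. So Kac's formula shows that $\int\beta(R)\,d\nu$ is the integral of $\lk(\gamma_z,K)$ against the measure induced by $\nu$ on $\Delta_r$. If the lemma fails, then $\lk(\gamma_z,K)\leq0$ for some $z$.

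Choose a Hamiltonian $H(t,x)$, compactly supported in the interior of $\Pi$, whose flow from $t=-\epsilon$ to $t=\epsilon$ carries $z'$ to $z$. To construct it, cut off an affine function that vanishes on the segment from $z'$ to $z$, in a thin neighborhood of that segment. This gives $|H|\leq Cr^2$ and $|\nabla_xH|\leq Cr$, with $C$ independent of $r,z,z'$. For small $r$ the forms $\lambda+sH\,dt$, $0\leq s\leq1$, are contact. So $\lambda'=\lambda+H\,dt$ is tight by Gray's theorem.

Inside $\Pi$ the Reeb trajectories of $\lambda'$ are graphs of the flow of $H$. Hence $\lambda'$ has a closed orbit $P$ with $\lk(P,K)=\lk(\gamma_z,K)\leq0$. Its orbits of period at most $T$ miss $\Pi$. They are therefore orbits of $\lambda$, with the same rotation and self-linking numbers. Proposition~\ref{prop_link}, applied to $\lambda'$ with $B=\emptyset$, gives $\lk(P,K)>0$, a contradiction.
\end{proof}

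\subsection{Proof of Proposition~\ref{prop_book}}

This last step is the argument of Schwartzman, Fried and Sullivan; see~\cite{Fried,SFS}. Let $y\in H^1(M_L;\Z)$ be the primitive positive multiple of the rational linking number with $L$. Let $\tilde L\subset S^3$ be the preimage of $L$. Then $y$ pulls back to a positive multiple of $\sum_K\lk(\cdot,K)$, where $K$ runs over the components of $\tilde L$.

Represent $y$ by a closed form $\beta$ that is positive on the oriented meridian circles of $\partial M_L$. An invariant probability measure on $M_L$ lifts to $S^3_{\tilde L}$ and projects from there to each $S^3_K$. By Lemma~\ref{lem_measure}, $\beta(R)$ has positive integral against every such measure. Let $\varphi^t$ be the flow on $M_L$ and put
\[
\beta_T=\frac1T\int_0^T(\varphi^t)^*\beta\,dt .
\]
For large $T$ we have $\beta_T(R)>0$ everywhere. Otherwise, a limit of averages over long orbit segments would be an invariant measure with non-positive integral. The flow permutes the oriented meridian circles, so $\beta_T$ is positive on them as well.

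Integrating $\beta_T$ gives a fibration $M_L\to\R/\Z$. Its fibers are connected, because $y$ is primitive. They are transverse to $R$, and every trajectory meets them in bounded time. They are also transverse to the meridian circles. Hence they project to immersed surfaces in $M$ whose boundaries cover $L$ positively. If $M=S^3$, then $y$ takes the value $1$ on each meridian, and these surfaces are embedded. \qed

\appendix

\section{Proof of Lemma~\ref{lem_generic}}\label{app}

The argument is a dimension count of the kind used in~\cite{Sh}. Let $\mathcal J$ be a separable Banach manifold of Floer $C_\varepsilon$-perturbations of $J_0$ supported in $\overline O$. Choose it so that its tangent vectors approximate, in $C^\infty$, all variations compactly supported in $O$. The rank of a continuous linear map to a finite-dimensional space is attained on any dense subspace. So we may use smooth variations when we estimate ranks.

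The curves that meet $O$ have injective points there. They therefore form a smooth universal moduli space, and for generic $J'\in\mathcal J$ they are all regular~\cite{MS}. We work on the open set $\mathcal U$ of pairs $(u,J')$ with $u$ regular and of a fixed genus. The projection $\mathcal U\to\mathcal J$ is a submersion with $d$-dimensional fibers.

Let $(u,z_0)$ be stationary for $q$, and suppose that it violates the conclusion. Mark $z_0$ and all critical points of $u$. This gives $v\leq\delta+1$ distinct points $z_i$. Let $k_i-1\geq0$ be the order of vanishing of $du$ at $z_i$. If $v=\delta+1$, then $z_0$ is not critical and all critical points are simple, so one of them fails to be an ordinary cusp.

There are countably many choices of $q$ and of these discrete data, and we fix one. Let $\mathcal U_v$ be the universal space with $v$ marked points. Its fibers over $\mathcal J$ have dimension $d+2v$. Use local charts in which the complex structure of the domain is fixed near the $z_i$, with holomorphic coordinates $s+it$. Our marked curve satisfies the following equations.
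\begin{itemize}
\item[(E1)] $\partial_s^lu(z_i)=0$ for $1\leq l<k_i$ and all $i$. These are $4\delta$ real equations.
\item[(E2)] $dh_q$ annihilates the complex line through $\partial_s^{k_0}u(z_0)$. These are two equations.
\item[(E3)] If $v=\delta+1$, then $\partial_s^3u\in\C\,\partial_s^2u$ at a specified critical point. These are two equations.
\item[(E4)] The derivative of $h_q(u(z_0))$ vanishes when $u$ varies with $J'$ and $z_0$ fixed.
\end{itemize}

\emph{The differentials of {\rm (E1)--(E3)} are independent.} Local solutions of $D\eta=0$ realize arbitrary values of $\partial_s^l\eta(z_i)$, $0\leq l\leq k$, for any given $k$. Cut off such local solutions to obtain a global section $\eta_0$. Let $\Omega\subset u^{-1}(O)$ be a small disk of injective immersed points, away from the $z_i$.

Twist $D$ by the divisor $-(k+1)\sum_i z_i$. The result is a Fredholm operator of Cauchy--Riemann type with bounded zero order term. By unique continuation, no non-zero element of its cokernel vanishes on $\Omega$. So there is a section $\eta_1=O(|z-z_i|^{k+1})$ such that $D(\eta_0-\eta_1)$ is smooth and compactly supported in $\Omega$. This error is cancelled by a variation of $J'$ supported near $u(\Omega)$. Thus tangent vectors to $\mathcal U$ realize all values of the above derivatives, and the independence follows.

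\emph{On the common kernel of these differentials, {\rm (E4)} has rank at least $d-2\delta$.} Vary $J'$ near $u(\Omega)$, keeping it fixed along the image of $u$. Then $u$ stays holomorphic and (E1)--(E3) continue to hold. The derivative of $D^N$ along this variation is a real linear bundle map $A$ supported in $\Omega$. It is given by the normal derivative of the variation of $J'$, so it can be prescribed arbitrarily.

An element $\eta\in\ker D^N$ then varies according to $D^N\dot\eta=-A\eta$. By~\eqref{eq_psi},
\[
\ell(\dot\eta(z_0))=-\operatorname{Re}\int\psi\wedge A\eta .
\]
If $\eta\neq0$, then both $\eta$ and $\psi$ have isolated zeros, so the right-hand side is non-zero for some $A$. Hence these variations realize every linear functional on $\ker D^N$, a space of dimension $d-2\delta$.

Altogether the equations have rank at least $d+2\delta+2$ if $v\leq\delta$, and at least $d+2\delta+4$ if $v=\delta+1$. In both cases the rank exceeds $d+2v$. So the set of violating marked curves is locally contained in a submanifold of $\mathcal U_v$ whose projection to $\mathcal J$ is Fredholm of negative index. Countably many such submanifolds suffice. By the Sard--Smale theorem, a generic $J'$ avoids their images. \qed

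\end{document}
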